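\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}\newcommand{\fv}{\mathfrak v}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}

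\title[Completed cohomology of complex hyperbolic lattices]{Completed cohomology and congruence kernels of complex hyperbolic lattices of the second type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An arithmetic lattice in $\SU(n-1,1)$ is defined by a central simple algebra $B$ over a CM field. Serre's conjecture predicts that its congruence kernel is infinite. For a matrix algebra this follows from Kazhdan's theta classes, but for division algebras there are vanishing theorems for the first Betti numbers of congruence subgroups. We prove the conjecture whenever $B$ ramifies only above one prime $p$, for every $n$ and all local invariants. More precisely, the $p$-adically completed first cohomology is a nonzero Banach space, and the congruence kernel maps onto $\Z_p^r$ for every $r$. The classes come from a line bundle of index one on an abelian variety in characteristic $p$, together with a Lefschetz theorem with torsion coefficients.
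\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, a totally real number field $F$ and a totally imaginary quadratic extension $E$ of $F$. Write $\A$ for the finite adeles of $F$ and $\A^p$ for their prime-to-$p$ part. Homomorphisms of topological groups are always continuous. Serre \cite{Se} conjectured that arithmetic lattices of real rank one have infinite congruence kernel. For the lattices in $\SU(n-1,1)$ defined by hermitian forms over $E$, this follows from Kazhdan's construction of congruence subgroups with positive first Betti number (\cite{Kaz}, see also \cite[Ch.~VIII]{BW}). The other arithmetic lattices, said to be of the \emph{second type}, involve a noncommutative division algebra. We prove the conjecture for all those whose algebra ramifies only above $p$, by constructing a $p$-adic substitute for Kazhdan's classes.

\subsection{The lattices and their congruence kernels}
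Let $B$ be a central simple $E$-algebra of degree $n\geqslant2$, and let $\tau$ be an involution of $B$ inducing complex conjugation on $E$. We assume that $\tau$ has signature $(n-1,1)$ at one real place of $F$ and is definite at the others. Put
$$H=\SU(B,\tau).$$
Up to commensurability, every arithmetic lattice in $\SU(n-1,1)$ is an arithmetic subgroup of such a group.

More generally, let $J$ be a simply connected, almost $F$-simple group with $J(F\otimes\R)$ noncompact. Let $\wh J$ be the completion of $J(F)$ for the topology defined by the arithmetic subgroups. Strong approximation gives an exact sequence
$$1\to C(J)\to\wh J\to J(\A)\to1,$$
which defines the \emph{congruence kernel} $C(J)$, a profinite group. For a compact subgroup $K\subset J(\A)$, let $\Pi_K\subset\wh J$ be its inverse image. If $K$ is open, $\Pi_K$ is the profinite completion of $\Gamma_K=J(F)\cap K$. So for a finite abelian group $R$ we have
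$$\Hom(C(J),R)=\varinjlim_K \mathrm H^1(\Gamma_K,R),$$
and $J(\A)$ acts on this group by conjugation. For a compact open subgroup $K^p\subset J(\A^p)$, the \emph{completed cohomology} of Calegari and Emerton \cite{CE} is, in degree one,
$$\wt{\mathrm H}^1(J,K^p)=\varprojlim_k\varinjlim_{K_p}\mathrm H^1(\Gamma_{K^pK_p},\Z/p^k)=\Hom(\Pi_{K^p},\Z_p).$$
In particular it is torsion free.

\subsection{Main result}

\begin{theo}\label{main}
Suppose that $B$ splits at every place of $E$ not dividing $p$.
\begin{enumerate}
\item For every sufficiently small $K^p$, we have $\wt{\mathrm H}^1(H,K^p)\otimes\Q_p\neq0$.
\item The congruence kernel $C(H)$ has $\Z_p^r$ as a quotient for every $r$. In particular, Serre's conjecture holds for $H$.
\end{enumerate}
\end{theo}

\begin{rema}\leavevmode
\begin{itemize}
\item There is no condition on $n$, on $p$, on $F$ or on the invariants of $B$ above $p$. For instance, $E$ can be an imaginary quadratic field in which $p=w\bar w$ splits, and $B$ can have invariants $a/n$ and $-a/n$ at $w$ and $\bar w$, for any integer $a$. We know of no published proof of Serre's conjecture for a lattice of the second type with $n\geqslant3$.
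\item When $B$ is a division algebra, the quotients of the ball are Kottwitz's simple Shimura varieties. For $n\geqslant 3$ their first Betti numbers vanish at all congruence levels, by Rogawski \cite{Ro} for $n=3$ and by Clozel \cite{Cl} if $B$ is everywhere locally split or division. In these cases the completed $\mathrm H^1$ is thus nonzero in characteristic zero, although every group $\mathrm H_1(\Gamma_K,\Z)$ is finite. Clozel's theorem also yields rigidity statements resembling those of higher rank \cite{Kl}. Part (2) shows that the resemblance does not extend to the congruence subgroup property.
\item Vanishing theorems away from the middle degree are proved in \cite{EG} and \cite{Ko} for mod $p$ cohomology, and in \cite{LP} for rational completed cohomology. Part (1) shows that, even for simple Shimura varieties, there is no such vanishing for the whole of $\wt{\mathrm H}^1$.
\item The theorem says nothing about algebras ramified above two different rational primes, so it does not give Serre's conjecture for all lattices of the second type. The restriction comes from Proposition~\ref{data}.
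\end{itemize}
\end{rema}

\subsection{Structure of the proof}\label{structure}
We choose a maximal subfield $M\subset B$ which is a CM field, with maximal real subfield $M^+$, and we write $\tau(b)=\alpha^{-1}b^*\alpha$. Here $*$ is a positive involution inducing complex conjugation on $M$, and $\alpha\in M^+$ is negative at exactly one real place. The hermitian form $\diag(\alpha,1)$ makes sense on $B^2$ and on $M^2$, and defines two $F$-groups
\begin{equation}\label{groups}
G=\SU\big(B^2,\diag(\alpha,1)\big),\qquad L=\Res_{M^+/F}\SU\big(M^2,\diag(\alpha,1)\big).
\end{equation}
Then $L\subset G$, and $H\subset G$ as the upper left corner. The symmetric spaces of $G$, $H$ and $L$ are complex balls of dimensions $2n-1$, $n-1$ and $1$. We construct a class on $G$, detect it on the curve attached to $L$, and then transfer it to $H$.

\begin{theo}\label{theta}
Suppose that $B$ splits away from $p$. For a suitable choice of $M$, $*$ and $\alpha$, there are $K^p\subset G(\A^p)$ and $\Theta\in\wt{\mathrm H}^1(G,K^p)$ whose pullback to $C(L)$ is nonzero.
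\end{theo}

The steps are as follows.
\begin{itemize}
\item There is a CM abelian variety $A$ with a line bundle $\cL$ whose cohomology lies in degree one. An arithmetic subgroup of $L$ acts on $(A,\cL)$, and an arithmetic subgroup of $G$ acts on its reduction at a place above $p$.
\item The second action need not lift to characteristic zero. By the rigidity of quasi-isogenies, it lifts modulo $p^k$ on a subgroup of $p$-power level, and this is all that completed cohomology requires.
\item The class $\Theta$ is read off from the action on $\mathrm H^1(A,\cL\otimes\mathcal I)$, where $\mathcal I$ is the ideal of the origin. On $L$ it can be computed over $\C$ with harmonic forms.
\end{itemize}
Kings and Sprang \cite{KS} obtain classes on arithmetic groups from equivariant coherent cohomology of abelian schemes, using the Poincar\'e bundle. A link between indefinite line bundles and indefinite theta series appears in \cite{Po}.

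For the transfer, fix a finite place $u\nmid p$ of $F$ which splits completely in $M$. Write $\res_H$ and $\res_L$ for pullback along $C(H)\to C(G)$ and $C(L)\to C(G)$.

\begin{theo}\label{lef}
Let $R=\Z/p^k$ and $h\in\Hom(C(G),R)$. Suppose that $\res_H(gh)$ is fixed by $H(F_u)$ for every $g\in G(\A)$. Then $2\res_L(h)=0$.
\end{theo}

This theorem needs no hypothesis on the ramification of $B$. With complex coefficients, injectivity of restriction to the Hecke translates of a subvariety is due to Oda \cite{Od} and Venkataramana \cite{Ve}; their proofs use Hodge theory and do not apply to torsion classes. We use instead the action of Frobenius above supersingular points, following Ihara \cite{Ih} (compare its use for CM points in \cite{Co}), and a theorem of Prasad and Rapinchuk \cite{PRap}.

\subsection{Plan of the article}
The first part proves Theorem~\ref{theta}:
\begin{itemize}
\item Section 2 constructs the abelian variety,
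\item Section 3 defines the class,
\item Section 4 shows that it is nonzero on $L$.
\end{itemize}
The second part passes from $L$ to $H$:
\begin{itemize}
\item Section 5 collects the facts we need on CM points and Shimura curves,
\item Section 6 proves Theorem~\ref{lef},
\item Section 7 deduces Theorem~\ref{main}.
\end{itemize}

\part{A theta class from characteristic $p$}

Throughout this part, $B$ splits away from $p$. We fix embeddings $\bar\Q\subset\C$ and $\bar\Q\subset\bar\Q_p$.

\section{An abelian variety with an action of $B$}

\begin{prop}\label{data}
There exist:
\begin{enumerate}
\item a CM field $M$ with $E\subset M\subset B$ and $[M:E]=n$, on which $\tau$ is complex conjugation;
\item an abelian variety $A_0$ over a number field $E_0\subset\bar\Q$, with complex multiplication by $\cO_M$ and good reduction $\bar A_0$ at the chosen place above $p$, and a polarization $\lambda_0$ whose Rosati involution $*$ is complex conjugation on $M$;
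\item an embedding $B\subset\End(\bar A_0)\otimes\Q$ extending that of $M$, with image stable under $*$;
\item an element $\alpha\in\cO_{M^+}$, negative at exactly one real place, such that $\tau(b)=\alpha^{-1}b^*\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply weak approximation in the $F$-vector space of $\tau$-symmetric elements. We find such an element $y$ whose reduced characteristic polynomial has $n$ distinct real roots at every real place, and is irreducible at some finite place where $E$ and $B$ split. Then $M^+=F(y)$ is totally real of degree $n$ over $F$, and we take $M=E(y)$.

(2) Since $B$ has an involution of the second kind, $\inv_wB=-\inv_{\bar w}B$ for $w\neq\bar w$, and $\inv_wB=0$ for $w=\bar w$. We attach a number $s_w\in[0,1]$ to each place $w\mid p$ of $E$. If $w=\bar w$, put $s_w=1/2$. From each pair $w\neq\bar w$ choose one place $w$, let $a_w\in[0,1)$ represent $\inv_wB$, and put $s_w=a_w/[E_w:\Q_p]$ and $s_{\bar w}=1-s_w$. In all cases
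\begin{equation}\label{slopes}
s_w+s_{\bar w}=1,\qquad s_w[E_w:\Q_p]\equiv\inv_wB\pmod\Z.
\end{equation}
For a place $w'\mid w$ of $M$, the number $s_w[M_{w'}:\Q_p]$ is an integer, because $M$ splits $B$. So there is a CM type $\Phi$ of $M$ which contains exactly this number of the embeddings inducing $w'$, for every $w'\mid p$. Indeed, the condition is automatic if $w'=\bar w'$, and otherwise the choice at $w'$ is free and determines the one at $\bar w'$. Take $(A_0,\lambda_0)$ of type $(M,\Phi)$, over a number field where it has good reduction.

(3) Let $\pi\in M$ be the Frobenius endomorphism of $\bar A_0$ over its residue field $\mathbb F_q$. The Shimura--Taniyama formula \cite{Ta} gives $\ord_{w'}(\pi)/\ord_{w'}(q)=s_w$. Hence $\pi^n/\mathrm N_{M/E}(\pi)$ has absolute value one at every place, and is a root of unity. After enlarging $E_0$ we may assume that $\pi\in E$.

By Tate's theorem \cite{Ta}, $\End(\bar A_0)\otimes\Q$ is central simple over $\Q(\pi)$. It splits at the finite places prime to $p$, and its invariant at a place above $p$ is $\ord(\pi)/\ord(q)$ times the local degree. The centralizer $B'$ of $E$ is therefore central simple over $E$, with invariant $s_w[E_w:\Q_p]$ at $w\mid p$ and $0$ elsewhere. It has degree $n$, since $M$ is a maximal commutative subalgebra. By \eqref{slopes}, $B'\cong B$, and by Skolem--Noether the isomorphism can be taken to be the identity on $M$. The involution $*$ preserves $E$, hence $B'$.

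(4) The involutions $\tau$ and $*$ agree on $E$, so $\tau(b)=\alpha^{-1}b^*\alpha$ for some invertible $\alpha=\alpha^*$. They agree on $M$, so $\alpha$ centralizes $M$ and lies in $M^+$. As $*$ is positive, the signature of $\tau$ at a real place of $F$ is given by the signs of $\alpha$ at the $n$ places of $M^+$ above it. It remains to multiply $\alpha$ by a suitable element of $F^\times$.
\end{proof}

We define $G$ and $L$ by \eqref{groups} with these data. Replacing $\lambda_0$ by $m^2\lambda_0$, for an integer $m\geqslant1$, changes none of the groups.

\section{The theta class}

\subsection{The line bundle}
Let $\cO$ be the ring of integers of the completion of $E_0$ at the chosen place. Put
$$A=A_0\times A_0,\qquad\lambda=\lambda_0\alpha\times\lambda_0\colon A\to A^\vee,\qquad\cL=(1,\lambda)^*\mathcal P,$$
where $\mathcal P$ is the Poincar\'e bundle. We view these objects over $E_0$, over $\C$ and over $\cO$. The line bundle $\cL$ is symmetric and rigidified at the origin, and its associated homomorphism $A\to A^\vee$ is the isogeny $2\lambda$.

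The Lie algebra of $A(\C)$ is $W=\bigoplus_{\xi\in\Phi}\C^2$. The hermitian form $\psi$ of $\cL$ is the orthogonal sum of positive multiples of the forms $\diag(\xi(\alpha),1)$, so it has exactly one negative eigenvalue.

A nondegenerate line bundle on an abelian variety over a field has nonzero cohomology in exactly one degree, which over $\C$ is the number of negative eigenvalues \cite[\S16]{Mu}. By semicontinuity this degree is $1$ on both fibres of $A/\cO$. Hence $N=\mathrm H^1(A,\cL)$ is a nonzero finite free $\cO$-module, the other cohomology groups vanish, and all this commutes with base change. If $\mathcal I$ is the ideal of the zero section, we obtain an exact sequence
\begin{equation}\label{ext}
0\to\cO\to\wt N\to N\to0,\qquad\wt N=\mathrm H^1(A,\cL\otimes\mathcal I),
\end{equation}
which also commutes with base change. The same sequence exists over $E_0$ and over $\C$.

Over any base, an automorphism $\gamma$ of $A$ with $\gamma^\vee\lambda\gamma=\lambda$ satisfies $\gamma^*\cL\cong(1,\gamma^\vee\lambda\gamma)^*\mathcal P=\cL$. There is exactly one such isomorphism compatible with the rigidification. So the group of these automorphisms acts on the corresponding base change of \eqref{ext}, trivially on the first term. This applies over $E_0$ and over $\cO$ to the congruence subgroup
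$$\Delta=L(F)\cap\mathrm M_2(\cO_M).$$

\subsection{Lifting automorphisms}
Let $\bar A$ be the special fibre of $A$, and put $\Gamma=G(F)\cap\End(\bar A)^\times$. This is a congruence subgroup, of the form $\Gamma_{K_{0,p}K_0^p}$. It contains $\Delta$, and its elements preserve $\lambda$ by the definition of $G$.

Put $A_k=A\otimes\cO/p^k$. By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Kat}, homomorphisms of abelian schemes over $\cO/p^k$ are determined by their reductions, and $\End(\bar A)/\End(A_k)$ is killed by a power of $p$. Therefore
$$\Gamma_k=\Gamma\cap\End(A_k)^\times$$
contains a principal congruence subgroup of $\Gamma$ of $p$-power level, and it acts on $(A_k,\lambda)$. Its action on the finite group $\wt N/p^k$ extends to its profinite completion, which contains $\Pi_{K_0^p}$. These actions are compatible as $k$ varies, and give a representation
$$\rho\colon\Pi_{K_0^p}\to\GL(\wt N)$$
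preserving \eqref{ext}. Note that $\Delta\subset\Gamma_k$ for all $k$. So the pullback of $\rho$ to $C(L)$ comes from the action of $\Delta$ on $\wt N$, extended to the profinite completion of $\Delta$.

\subsection{The action on $N$}
We show that $\rho$ becomes unipotent after shrinking the level away from $p$. To do this we embed $G$ in the isotropic group
$$G'=\SU\big(B^4,\diag(\alpha,1,-\alpha,-1)\big).$$
The following is a known case of the congruence subgroup problem.

\begin{lemm}\label{csp}
We have $C(G')=1$.
\end{lemm}

\begin{proof}
The $F$-rank of $G'$ is at least $2$, so $C(G')$ is central \cite{Ra}, and $G'(F)$ is perfect. For a finite set $S$ of places containing the infinite ones, let $\mathrm M(S,G')$ be the metaplectic kernel: the group of topological central extensions by $\R/\Z$ of the adelic points of $G'$ away from $S$ which split over $G'(F)$. The dual of $C(G')$ is then $\mathrm M(\infty,G')$ (see \cite[\S\S7.2, 9.5]{PlR}).

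For isotropic groups, $\mathrm M(S,G')$ is trivial as soon as $S$ contains a finite place \cite{PRag}. So an element of $\mathrm M(\infty,G')$ is determined by its restriction to $G'(F_u)=\SL_{4n}(F_u)$, and hence by its restriction to a root subgroup $\SL_2(F_u)$ \cite{Mo}. The second and fourth coordinates define a subgroup $\Res_{M^+/F}\SL_2$ of $G'$ whose $F_u$-points contain such a root subgroup. Finally $\mathrm M(\infty,\SL_{2}/M^+)$ is trivial, because $M^+$ has a real place \cite{Mo}.
\end{proof}

\begin{lemm}\label{tame}
Let $J$ be $G$ or $L$, and let $K^p\subset J(\A^p)$ be compact open. Every homomorphism $K^p\to\GL_r(\cO)$ has open kernel.
\end{lemm}

\begin{proof}
The inverse image of an open pro-$p$ subgroup contains an open product $\prod_{v\nmid p}K_v$. We can take each $K_v$ to be either pro-$\ell$ or hyperspecial, where $\ell\neq p$ is the residue characteristic of $v$. In both cases $K_v$ is generated by its pro-$\ell$ subgroups, since $J$ is simply connected. So each $K_v$ maps trivially, and so does the product.
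\end{proof}

\begin{prop}\label{unip}
There is an open subgroup $K^p\subset K_0^p$ such that $\Pi_{K^p}$ acts trivially on $N$.
\end{prop}

\begin{proof}
Let $d=\dim A$. Equip $A\times A$ with $\lambda\times(-\lambda)$ and the line bundle $\cL\boxtimes\cL^{-1}$. Its cohomology in degree $d$ is $N\otimes N^-$, where $N^-=\mathrm H^{d-1}(A,\cL^{-1})$ is free and nonzero. As above, the congruence subgroup $G'(F)\cap\End(A_k\times A_k)^\times$ acts on the finite group $(N\otimes N^-)/p^k$. By Lemma~\ref{csp}, the kernel of this action is a congruence subgroup.

Restrict along $G\to G'$, $\gamma\mapsto(\gamma,1)$. We find that the kernel of the action of $\Gamma_k$ on $N/p^k$ is a congruence subgroup. So $C(G)$ acts trivially on $N$, and $\Pi_{K_0^p}$ acts on $N$ through $K_0^p$. Now apply Lemma~\ref{tame}.
\end{proof}

We can thus define a homomorphism
$$\boldsymbol\Theta=\rho-1\colon\Pi_{K^p}\to\Hom_\cO(N,\cO).$$

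\section{Non-vanishing on the curve}

The aim of this section is the following statement, from which we then deduce Theorem~\ref{theta}.

\begin{prop}\label{nonsplit}
After replacing $\lambda_0$ by $m^2\lambda_0$ for a suitable $m\geqslant1$, the sequence $0\to\C\to\wt N_\C\to N_\C\to0$ has no $\Delta$-equivariant splitting.
\end{prop}

\subsection{Harmonic forms}
Write $W=W_0\oplus W'$, where $W_0$ is the summand $\C^2$ of signature $(1,1)$. Choose an orthogonal basis $e_0,e_1$ of $W_0$ with $\psi(e_0,e_0)=-1$ and $\psi(e_1,e_1)=1$, and let $t_0,t_1$ be the corresponding coordinates. The unit disc $\D$ parametrizes the negative lines $\C(e_0+ze_1)$ of $W_0$. The group $\Delta$ acts on $\D$. The quotient is compact, because $n\geqslant2$ and so $\diag(\alpha,1)$ is definite at some real place of $M^+$.

For $z\in\D$, changing the sign of $\psi$ on the corresponding line gives a flat K\"ahler metric on $A(\C)$. Its volume form does not depend on $z$. Give $\cL$ a hermitian metric with translation invariant curvature, which is unique up to a scalar, and let $\nabla$ be its Chern connection. For $\phi\in N_\C$, let $\vartheta_z(\phi)$ be the representative of $\phi$ which is harmonic for the metric attached to $z$. It depends smoothly on $z$.

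The next lemma is classical (see \cite[\S3.5]{BL}).

\begin{lemm}\label{harm}
The harmonic $(0,1)$-forms for $z$ are the forms $f\,(d\bar t_0-z\,d\bar t_1)$, where $f$ is a smooth section of $\cL$ satisfying
\begin{equation}\label{eqs}
(\nabla_{e_0}+z\nabla_{e_1})f=0,\qquad(z\nabla_{\bar e_0}+\nabla_{\bar e_1})f=0,\qquad\nabla_{\bar e}f=0\quad(e\in W').
\end{equation}
\end{lemm}

\begin{proof}
The orthogonal complement of the negative line is $\C(\bar ze_0+e_1)\oplus W'$. The last two conditions say that the form is $\bar\partial$-closed, and the first says that it is $\bar\partial^*$-closed. Now replace the complex structure on the negative line by its conjugate. On the resulting complex torus, $\nabla$ makes $\cL$ an ample line bundle, with the same Euler characteristic up to sign, and \eqref{eqs} describes its holomorphic sections. So the solutions form a space of dimension $\dim N_\C$.
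\end{proof}

\begin{lemm}\label{holo}
The form $\vartheta_z(\phi)$ is holomorphic in $z$, and its $L^2$-norm for the metric attached to $z$ does not depend on $z$. In particular $\Delta$ preserves a hermitian norm on $N_\C$.
\end{lemm}

\begin{proof}
Write $\vartheta_z(\phi)=f_z(d\bar t_0-z\,d\bar t_1)$. Its derivatives in $z$ and $\bar z$ are $\bar\partial$-exact, since its class is constant. The equations \eqref{eqs} are holomorphic in $z$, so $\partial f_z/\partial\bar z$ also satisfies them. Thus $\partial\vartheta_z(\phi)/\partial\bar z$ is harmonic and exact, hence zero.

Up to a constant, the squared norm is $(1-|z|^2)\|f_z\|^2$. At $z=0$, write $\partial\vartheta_z(\phi)/\partial z=\bar\partial\eta$. Comparing the coefficients of $d\bar t_0$ gives $\partial f_z/\partial z=\nabla_{\bar e_0}\eta$. Therefore
$$\langle\partial f_z/\partial z,f_0\rangle=-\langle\eta,\nabla_{e_0}f_0\rangle=0,$$
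and $0$ is a critical point of the norm. A change of the basis $e_0,e_1$ moves any point of $\D$ to $0$, so the norm is constant.

Finally, $\delta\in\Delta$ acts isometrically on $\cL$, and carries the metric attached to $z$ to the one attached to $\delta z$. So it preserves the resulting norm on $N_\C$.
\end{proof}

\subsection{Proof of Proposition~\ref{nonsplit}}
The Dolbeault resolution identifies $\wt N_\C$ with the space of $\bar\partial$-closed $\cL$-valued $(0,1)$-forms, modulo the forms $\bar\partial\eta$ with $\eta(0)=0$. So $\vartheta_z$ defines a linear splitting $s_z\colon N_\C\to\wt N_\C$. It is holomorphic in $z$, and $\delta s_z\delta^{-1}=s_{\delta z}$ for $\delta\in\Delta$.

Suppose that $s$ is an equivariant splitting. Then $z\mapsto s_z-s$ is a holomorphic equivariant map from $\D$ to the dual of $N_\C$. By Lemma~\ref{holo} its norm is a function on the compact space $\Delta\backslash\D$, so the map is constant by the maximum principle. It therefore suffices to arrange that $s_z$ is not constant.

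Fix $\phi\neq0$ and $z\neq0$. By Lemma~\ref{harm} we have $\vartheta_z(\phi)\neq\vartheta_0(\phi)$, so
$$\vartheta_z(\phi)-\vartheta_0(\phi)=\bar\partial\eta$$
for a nonzero smooth section $\eta$. Torsion points are dense in $A(\C)$, so there is a point $a$ of some finite order $m$ with $\eta(a)\neq0$.

Let $\mu\colon A\to A$ be the map $y\mapsto my+a$. The translate of $\cL$ by $a$ differs from $\cL$ by an $m$-torsion point of $A^\vee$, so $\mu^*\cL\cong[m]^*\cL\cong\cL^{m^2}$. This is the line bundle obtained from $m^2\lambda_0$. Pullback by $\mu$ preserves the equations \eqref{eqs}, so
$$\vartheta_z(\mu^*\phi)-\vartheta_0(\mu^*\phi)=\bar\partial(\mu^*\eta),\qquad(\mu^*\eta)(0)\neq0.$$
The primitive $\mu^*\eta$ is unique, since $\cL^{m^2}$ has no nonzero holomorphic section. Hence $s_z\neq s_0$ for $\cL^{m^2}$. \qed

\subsection{Proof of Theorem~\ref{theta}}
Choose $\lambda_0$ as in Proposition~\ref{nonsplit}, and suppose that $\boldsymbol\Theta$ vanishes on $C(L)$. Then the action of $\Delta$ on $\wt N$ extends to the closure $\bar\Delta$ of $\Delta$ in $L(\A)$. By Lemma~\ref{tame}, it factors through a compact $p$-adic Lie group with semisimple Lie algebra. By Weyl's theorem, \eqref{ext} tensored with $\Q_p$ has a splitting equivariant for an open subgroup. By averaging, it has one equivariant for $\Delta$.

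The existence of an equivariant splitting is the solvability of a system of linear equations over $E_0$. So there is also one over $\C$, contradicting Proposition~\ref{nonsplit}. Thus $\boldsymbol\Theta$ is nonzero on $C(L)$, and we take for $\Theta$ its composite with a suitable $\Z_p$-linear form. \qed

\part{A Lefschetz theorem with torsion coefficients}

In this part $M$, $*$ and $\alpha$ are any data as in \S\ref{structure}, and $R=\Z/p^k$. We embed $M$ in $\bar\Q\subset\C$ above the real place of $M^+$ where $\alpha$ is negative.

\section{CM points and supersingular points}

\subsection{The three towers}\label{towers}
For $J\in\{G,H,L\}$, let $\mathbf J$ be the corresponding full unitary group, viewed over $\Q$. These three groups contain the torus
$$T=\{\diag(t,1): t\in M,\ t\bar t=1\}.$$
Let $x\colon\C^\times\to T(\R)$ send $z$ to the element equal to $z/\bar z$ at the chosen infinite place of $M$ and to $1$ at the others. The conjugacy class of $x$ defines a Shimura datum of abelian type for each $\mathbf J$, whose domain is the ball $\mathbb B_J$. The three balls thus have the special point $x$ in common.

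For a neat compact open subgroup $K\subset J(\A)$, put
$$X^J_K=J(F)\backslash\big(\mathbb B_J\times J(\A)/K\big)=\Gamma_K\backslash\mathbb B_J.$$
This is a geometric connected component of a Shimura variety for $\mathbf J$, hence a variety over $\bar\Q$ \cite{De}. The points $[x,g]$, for $g\in J(\A)$, are dense in it. For $J\in\{H,L\}$, $g\in G(\A)$ and $K'\subset J(\A)\cap gKg^{-1}$, there is a morphism
$$j_g\colon X^J_{K'}\to X^G_K,\qquad[y,a]\mapsto[y,ag].$$
In the limit over the levels, it induces $h\mapsto\res_J(gh)$ on $\mathrm H^1$.

The reflex field of $(T,x)$ is $M$. By the definition of canonical models \cite[\S2.2]{De}, an element of $\Gal(\bar\Q/M)$ whose image in the abelianization corresponds to the idele $s$ sends $[x,g]$ to $[x,(s/\bar s)^{\pm1}g]$. The sign depends on conventions and will not matter.

Let $\fv$ be a finite place of $M^+$ inert in $M$, with residue field $\mathbb F_q$. Fix an embedding $\bar\Q\subset\bar M_\fv$ over $M$. Choose a lift $\sigma\in\Gal(\bar M_\fv/M_\fv)$ of the $q^2$-power Frobenius which corresponds, under local class field theory, to an element of $M^+_\fv$. Then $s=\bar s$, so $\sigma$ fixes all the points $[x,g]$, at every level. It follows that $\sigma$ preserves each component $X^J_K$ and acts on it semilinearly. These actions commute with the maps $j_g$, because they do so on a dense set of points.

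\subsection{Reduction of the curve}\label{reduction}
We have $L=\Res_{M^+/F}\SL_1(Q)$, where $Q=M\oplus Mj$ is the quaternion algebra over $M^+$ with $j^2=-\alpha$. It splits at exactly one real place. So the $X^L_K$ are compact Shimura curves, and $x$ is a CM point for $M$.

Keep $\fv$ as above, and assume that $Q$ splits at $\fv$, that $\fv\nmid p$ and that $q>9$. Write $L(\A)=\SL_2(M^+_\fv)\times L^\fv$. Let $U_\fv$ and $U'_\fv$ be the stabilizers of two adjacent vertices of the tree of $\SL_2(M_\fv^+)$. For a neat level $K^\fv\subset L^\fv$, consider the three curves of levels $U_\fv K^\fv$, $U'_\fv K^\fv$ and $(U_\fv\cap U'_\fv)K^\fv$.

We use the following facts, due to Ihara, Morita and Carayol (see \cite{Ca}, \cite{Ja} for the Iwahori level, and \cite[\S3]{CV} for the reduction of CM points). Over the valuation ring of $\bar M_\fv$, these curves have proper models $\cC$, $\cC'$ and $\cC_0$, with projections $\pi\colon\cC_0\to\cC$ and $\pi'\colon\cC_0\to\cC'$. The first two models are smooth. A bar denotes the special fibre.
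\begin{itemize}
\item[(a)] The curve $\bar\cC_0$ is the union of $\bar\cC$ and $\bar\cC'$, crossing transversally at the supersingular points. On these two components, $\pi=(\mathrm{id},\beta')$ and $\pi'=(\beta,\mathrm{id})$, where $\beta$ and $\beta'$ are purely inseparable of degree $q$.
\item[(b)] The supersingular points of $\bar\cC$ are the reductions of the points $[x,l]$ with $l\in L^\fv$.
\item[(c)] Let $I$ be the group of norm one elements in the totally definite quaternion algebra over $M^+$ which is isomorphic to $Q$ at all finite places other than $\fv$. These local isomorphisms can be chosen, independently of $K^\fv$, so that for the resulting embedding $I\subset L^\fv$ the points $[x,il]$ and $[x,l]$ have the same reduction for all $i\in I$ and $l\in L^\fv$.
\end{itemize}

Since the genus is at least $2$, the smooth model $\cC$ is unique, so $\sigma$ acts on it. Since $\fv\nmid p$, the categories of $R$-torsors on $\cC$, on its generic fibre and on $\bar\cC$ are equivalent.

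Let $\cT$ be an $R$-torsor on the generic fibre of $\cC$, equipped with a lift of $\sigma$ commuting with $R$. For $l\in L^\fv$, this lift acts on the fibre above $[x,l]$ as translation by an element $\varphi_\cT(l)\in R$. The second part of the next lemma is Ihara's argument \cite{Ih}.

\begin{lemm}\label{ihara}\leavevmode
\begin{enumerate}
\item We have $\varphi_\cT(il)=\varphi_\cT(l)$ for $i\in I$ and $l\in L^\fv$.
\item If $\varphi_\cT$ is constant on $L^\fv$, there is an $R$-torsor $\cT'$ on $\cC'$ with $\pi^*\cT\cong\pi'^*\cT'$.
\end{enumerate}
\end{lemm}

\begin{proof}
The fibre of $\cT$ above $[x,l]$ is identified, compatibly with $\sigma$, with the fibre of $\bar\cT$ above the reduction of $[x,l]$. So (1) follows from (c).

For (2), we change the lift of $\sigma$ by a translation so that $\varphi_\cT=0$. On the points of $\bar\cC$, the element $\sigma$ acts through a purely inseparable endomorphism $\mathrm{Fr}$ of degree $q^2$. By (b), it fixes the supersingular points. The lift of $\sigma$ gives an isomorphism
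\begin{equation}\label{frobiso}
\bar\cT\cong\mathrm{Fr}^*\bar\cT
\end{equation}
which is the identity above each supersingular point.

We claim that $\mathrm{Fr}=\beta'\beta$. By (a), $\beta'\beta$ is also purely inseparable of degree $q^2$ and fixes the supersingular points. So the two maps differ by an automorphism of $\bar\cC$ fixing these points. Let $\mathsf g$ be the common genus of $\bar\cC$ and $\bar\cC'$, and let $\mathsf s$ be the number of supersingular points. The generic fibre of $\pi$ is \'etale of degree $q+1$. Computing the genus of $\cC_0$ on its two fibres gives
$$(q+1)(\mathsf g-1)+1=2\mathsf g+\mathsf s-1,$$
so $\mathsf s=(q-1)(\mathsf g-1)>2\mathsf g+2$. A nontrivial automorphism has at most $2\mathsf g+2$ fixed points, which proves the claim.

Put $\bar\cT'=\beta'^*\bar\cT$, and compare $\pi^*\bar\cT$ with $\pi'^*\bar\cT'$. On the component $\bar\cC'$ they are equal. On the component $\bar\cC$ they are $\bar\cT$ and $\mathrm{Fr}^*\bar\cT$, which are identified by \eqref{frobiso}. These two identifications agree at the nodes, so the torsors are isomorphic on $\bar\cC_0$. By proper base change, $\bar\cT'$ and this isomorphism lift to the models.
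\end{proof}

\subsection{Classes invariant at many places}
Let $M_1\subset\bar\Q$ be a finite Galois extension of $M^+$ containing $M$ and $\mu_{4p}$. Let $P$ be a set of places of $M^+$ obtained by removing finitely many elements from the set of unramified places whose Frobenius class in $\Gal(M_1/M^+)$ is that of complex conjugation. Each $\fv\in P$ is inert in $M$, the place of $M$ above it splits completely in $M_1$, and its residue cardinality satisfies $q\equiv-1\pmod{4p}$. We assume that each $\fv\in P$ satisfies the conditions of \S\ref{reduction}.

We use the following special case of \cite[Theorem B]{PRap}. That theorem assumes the Margulis--Platonov conjecture, which is known for quaternion algebras \cite[Ch.~9]{PlR}. Its condition on the Frobenius class is empty for inner forms.

\begin{theo}[Prasad--Rapinchuk]\label{pr}
Let $Q$ be a quaternion algebra over a number field. Let $S$ be a set of places containing the infinite places and no finite place where $Q$ ramifies. Suppose that $S$ contains all but finitely many of the places with a given Frobenius class in a finite Galois extension. Then every subgroup of finite index in an $S$-arithmetic subgroup of $\SL_1(Q)$ is an $S$-congruence subgroup.
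\end{theo}

Write $L(\A)=L_P\times L^P$, where $L_P$ is the restricted product over $P$. Fix a neat compact open subgroup $K^P\subset L^P$. The group $\Delta_P=L(F)\cap(L_P\times K^P)$ is dense in $L_P$ by strong approximation. For a finite subset $Z\subset P$, put
$$U_Z=\prod_{\fv\in Z}U'_\fv\times\prod_{\fv\in P\setminus Z}U_\fv,\qquad\Delta(Z)=\Delta_P\cap U_Z.$$

\begin{prop}\label{many}
Let $\chi\colon\Delta(\emptyset)\to R$ be a homomorphism. Suppose that for each $\fv\in P$ there is a homomorphism $\Delta(\{\fv\})\to R$ which agrees with $\chi$ on $\Delta(\emptyset)\cap\Delta(\{\fv\})$. Then the kernel of $2\chi$ is a congruence subgroup.
\end{prop}

\begin{proof}
Let $\mathcal H=\varinjlim_U\Hom(\Delta_P\cap U,R)$, where $U$ runs through the compact open subgroups of $L_P$. This is a smooth representation of $L_P$, and for each $U$ there is an inflation--restriction sequence
\begin{equation}\label{infres}
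0\to\mathrm H^1(U,R)\to\Hom(\Delta_P\cap U,R)\to\mathcal H^U\to\mathrm H^2(U,R).
\end{equation}
The image of $\chi$ in $\mathcal H$ is fixed by $U_\emptyset$ and, by hypothesis, by each $U'_\fv$. These groups generate $L_P$, so the image is fixed by $L_P$.

The group $U_Z$ is an extension of $\prod_{\fv\in P}\SL_2(\mathbb F_q)$ by a profinite group of order prime to $p$. For $q>9$, the group $\SL_2(\mathbb F_q)$ is perfect with trivial Schur multiplier. So $\mathrm H^1(U_Z,R)=\mathrm H^2(U_Z,R)=0$. By \eqref{infres}, there is a unique $\chi_Z\colon\Delta(Z)\to R$ with the same image in $\mathcal H$ as $\chi$, and $\chi_\emptyset=\chi$.

On $\Delta(Z)\cap\Delta(Z')$, the difference $\chi_Z-\chi_{Z'}$ comes from a homomorphism $U_Z\cap U_{Z'}\to R$. The source is a product of maximal compact and Iwahori subgroups, so this homomorphism factors through a product of groups $\mathbb F_q^\times$. Since $q\equiv-1\pmod{4p}$, it is killed by $2$. Hence the homomorphisms $2\chi_Z$ agree on all intersections.

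For a finite set $P'\subset P$, consider the elements of $\Delta_P$ which lie in $U_\fv$ for all $\fv\in P\setminus P'$. They form a group acting on the product of the trees at the places of $P'$. By density, a cube is a strict fundamental domain, with vertex stabilizers $\Delta(Z)$ for $Z\subset P'$. The product of trees is simply connected, so this group is the sum of the $\Delta(Z)$ amalgamated along their intersections \cite[II.12.21]{BH}. Letting $P'$ grow, we find that $2\chi$ extends to a homomorphism $\Delta_P\to R$. By Theorem~\ref{pr}, its kernel is defined by congruence conditions.
\end{proof}

\section{Proof of the Lefschetz theorem}

Let $h$ satisfy the hypothesis of Theorem~\ref{lef}.

\subsection{The Frobenius function}
Represent $h$ by an $R$-torsor $\cT$ on $X^G_K$, where $K=\prod_vK_v$ and one of the factors is small enough to force neatness. Choose $M_1$ as above, large enough that $X^G_K$ and $\cT$ are defined over $M_1$. Choose $P$ accordingly, removing enough places that the following hold for each $\fv\in P$, with $v$ the place of $F$ below it:
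\begin{itemize}
\item $v\neq u$, and $v$ is not the place that forces neatness;
\item $K_v\cap L(F_v)$ is a product of hyperspecial subgroups, whose factor at $\fv$ we take as $U_\fv$.
\end{itemize}

Fix $\fv\in P$, and let $\sigma$ be as in \S\ref{towers}. It fixes $M_1$, so it acts on $\cT$. On the fibre above $[x,g]$ it acts as translation by an element $\varphi(g)$. This defines a function
$$\varphi\colon G(\A)/K\to R.$$
We shall show that it is constant on $L^\fv$. It has one invariance property coming from $H$ and another coming from $L$.

\begin{lemm}\label{invH}
We have $\varphi(bg)=\varphi(g)$ for all $b\in H(F_u)$ and $g\in G(\A)$.
\end{lemm}

\begin{proof}
Fix $g$. By hypothesis $\res_H(bgh)=\res_H(gh)$, so the torsor $j_{bg}^*\cT-j_g^*\cT$ is trivial on $X^H_{K'}$ for small $K'$. This variety is connected, so $\sigma$ permutes the components of the torsor by a single translation. Hence
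$$\kappa(b)=\varphi(abg)-\varphi(ag)$$
does not depend on $a\in H(\A)$. It follows that $\kappa(bb')=\kappa(b)+\kappa(b')$. As $H(F_u)=\SL_n(F_u)$ is perfect, $\kappa=0$.
\end{proof}

Let $G(\A^v)\subset G(\A)$ be the subgroup of elements with trivial component at $v$.

\begin{lemm}\label{invI}
We have $\varphi(ig)=\varphi(g)$ for all $i\in I$ and $g\in G(\A^v)$.
\end{lemm}

\begin{proof}
The level $K'=L(\A)\cap gKg^{-1}$ is neat and has the factor $U_\fv$ at $\fv$. For the torsor $j_g^*\cT$ on $X^L_{K'}$ we have $\varphi_{j_g^*\cT}(l)=\varphi(lg)$. Apply Lemma~\ref{ihara}(1).
\end{proof}

\subsection{Combining the two invariances}

\begin{prop}\label{const}
The function $\varphi$ is constant on $L^\fv$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of $s\in G(\A^v)$ such that $\varphi(sg)=\varphi(g)$ for all $g\in G(\A^v)$. This is a closed subgroup, and it contains $H(F_u)$ by Lemma~\ref{invH}.

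Let $i\in I$ have its components at the places above $v$, other than $\fv$, in $K_v$. By Lemma~\ref{invI} and right invariance under $K$, the component of $i$ away from $v$ lies in $\Sigma$. Therefore $\Sigma$ contains $i_uH(F_u)i_u^{-1}$. By weak approximation, the components $i_u$ of such elements are dense in $L(F_u)$. So $\Sigma$ contains all conjugates of $H(F_u)$ under $L(F_u)$.

Since $u$ splits completely in $M$, there is an isomorphism $G(F_u)\cong\SL_{2n}(F_u)$, with a basis $e_1,\dots,e_n,e'_1,\dots,e'_n$ of the standard representation, such that
$$H(F_u)=\SL\big(\langle e_1,\dots,e_n\rangle\big),\qquad L(F_u)=\prod_{r=1}^n\SL\big(\langle e_r,e'_r\rangle\big).$$
Conjugate the elementary matrices of $H(F_u)$ by the Weyl elements of $L(F_u)$. This gives all elementary matrices between a vector of $\{e_r,e'_r\}$ and a vector of $\{e_s,e'_s\}$, for $r\neq s$. Their commutators give the remaining elementary matrices. Hence $\Sigma\supset G(F_u)$, and in particular $\varphi(l_u)=\varphi(1)$ for $l_u\in L(F_u)$.

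Finally, the definite quaternion algebra defining $I$ splits above $u$. Strong approximation gives $L^\fv=I\cdot L(F_u)\cdot(K\cap L^\fv)$. For $l=il_uk$ in this decomposition, Lemma~\ref{invI} gives $\varphi(l)=\varphi(l_u)=\varphi(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lef}]
Write $K\cap L(\A)=U_\emptyset K^P$, and let $\chi\colon\Delta(\emptyset)\to R$ be the class of the torsor $j_1^*\cT$ on the curve of this level. For every $\fv\in P$, Proposition~\ref{const} allows us to apply Lemma~\ref{ihara}(2) to this torsor. So $\chi$ satisfies the hypothesis of Proposition~\ref{many}, and $2\chi$ vanishes on a congruence subgroup. This means that $2\res_L(h)=0$.
\end{proof}

\section{End of the proof}

We now prove Theorem~\ref{main}. Let $\Theta\colon\Pi_{K^p}\to\Z_p$ be given by Theorem~\ref{theta}. Choose $k$ so large that $2\Theta$ is nonzero modulo $p^k$ on $C(L)$, and let $h$ be the restriction of $\Theta\bmod p^k$ to $C(G)$.

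By Theorem~\ref{lef}, there is $g\in G(\A)$ such that $\res_H(gh)$ is not fixed by $H(F_u)$. The stabilizer of $h$ is open, so by strong approximation we may take $g\in G(F)$. Put $K^p_H=H(\A^p)\cap gK^pg^{-1}$. The homomorphism $\delta\mapsto g^{-1}\delta g$ from $\wh H$ to $\wh G$ maps $\Pi_{K_H^p}$ into $\Pi_{K^p}$. We can therefore define
$$\Theta_H\in\wt{\mathrm H}^1(H,K_H^p),\qquad\Theta_H(\delta)=\Theta(g^{-1}\delta g).$$
Its restriction $\theta$ to $C(H)$ reduces modulo $p^k$ to $\res_H(gh)$. So $\theta$ is not fixed by $H(F_u)$, and in particular $\theta\neq0$. Hence $\Theta_H$ remains nonzero at every smaller tame level. As completed cohomology in degree one is torsion free, this proves (1).

The homomorphism $\theta$ is fixed by $K_H^p$, because it extends to $\Pi_{K^p_H}$. Its translates under $H(F_u)$ therefore span a nontrivial smooth representation of $\SL_n(F_u)$ inside $\Hom(C(H),\Q_p)$. Such a representation is infinite dimensional, since $\SL_n(F_u)$ has no proper open normal subgroup. So for every $r$ there are $r$ linearly independent homomorphisms $C(H)\to\Z_p$. Together they map $C(H)$ onto an open subgroup of $\Z_p^r$, and this subgroup is isomorphic to $\Z_p^r$. This proves (2). \qed

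\end{document}
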